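\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\bits}{\{0,1\}}
\newcommand{\F}{\mathbb F}
\newcommand{\FD}{\mathsf D}
\newcommand{\TIME}{\mathsf{TIME}}
\newcommand{\ATIME}{\mathsf{ATIME}}
\newcommand{\hash}{\operatorname{hash}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde O}
\newcommand{\cL}{\mathcal L}

\title{Depth Is Polynomially Smaller than Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Paterson and Valiant (1976) showed that every Boolean circuit of size $s$ is equivalent to one of depth $O(s/\log s)$.
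Dymond and Tompa (1985) showed that deterministic time $t$ is contained in alternating time $O(t/\log t)$.
Williams (2025) asked whether the saving can be made polynomial.

We prove that it can.
Every function $f$ with a circuit of size $s$ has formula depth
\[\FD(f)=O\bigl(s^{3/4}\log^{1/4}s\bigr).\]
The construction is uniform and also applies to computations with random access to memory.
In particular,
\[\TIME[t]\subseteq\ATIME\bigl[t^{3/4}\polylog t\bigr],\]
both for multitape Turing machines and for word RAMs.

It follows that, for every $c<4/3$, neither model can evaluate quantified Boolean formulas in time $O(n^c)$.
Previously, it was open whether this problem requires superlinear time.
\end{abstract}

\section{Parallelizing an Arbitrary Computation}\label{sec:intro}

Consider a Boolean function $f$ computed by a circuit with $s$ gates of fan-in two.
This circuit may have depth close to $s$, and we ask how much of that depth is unavoidable when the number of gates is unrestricted.
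A circuit unfolds into a formula of the same depth, so we are asking how large the formula depth $\FD(f)$ can be in terms of $s$.
The uniform version of the question asks how quickly an alternating Turing machine~\cite{CKS81} can simulate $t$ steps of a deterministic computation.

Both questions go back to the theorem of Hopcroft, Paul, and Valiant~\cite{HPV77} that time $t$ can be simulated in space $O(t/\log t)$.
Paterson and Valiant~\cite{PV76} proved that $\FD(f)=O(s/\log s)$, and Dymond and Tompa~\cite{DT85} proved that $\TIME[t]\subseteq\ATIME[t/\log t]$.
These arguments use only the graph of the computation, and some graphs of size $s$ and bounded in-degree require $\Omega(s/\log s)$ pebbles~\cite{PTC77}.
Better bounds are known in restricted models, such as formulas~\cite{Spi71} and one-tape machines~\cite{PPR80}.
Parallel RAMs with exponentially many processors achieve a nearly quadratic speedup~\cite{DT85,Mak97}.
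This does not reduce depth, however, because a single step of such a machine accesses a table of exponential size.

For space, the logarithmic saving has recently become a polynomial one.
Building on the tree evaluation algorithm of Cook and Mertz~\cite{CM24}, Williams~\cite{Wil25} simulated multitape time $t$ in space $O(\sqrt{t\log t})$, and Shalunov~\cite{Sha25} evaluated circuits of size $s$ in space $O(\sqrt{s\log s})$.
The general conversion of space into depth squares the bound, so these results give no saving in depth.
Williams~\cite[Section~5]{Wil25} asked whether $\TIME[t]\subseteq\ATIME[t^{1-\delta}]$ for some constant $\delta>0$.
He observed that this would follow from a space simulation with exponent below $1/2$.
Such a simulation has since been found for one-tape machines~\cite{OAI26}, but to our knowledge not for multitape machines.
We answer his question directly, for every $\delta<1/4$.

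\subsection{Size Versus Depth}

\paragraph{Circuits.}
Our circuits may use arbitrary gates of fan-in two, and $\FD(f)$ denotes the minimum depth of a De Morgan formula for $f$.

\begin{restatable}{theorem}{mainCircuit}\label{thm:circuit}
If $f$ has a circuit of size $s\ge2$, then
\[\FD(f)=O\bigl(s^{3/4}\log^{1/4}s\bigr).\]
\end{restatable}

To our knowledge, this is the first asymptotic improvement of the bound $O(s/\log s)$ of~\cite{PV76}.
For example, circuits of linear size on $n$ inputs have formulas of size $2^{O(n^{3/4}\log^{1/4}n)}$, where the previous bound was $2^{O(n/\log n)}$.
In the other direction, a function of formula depth $\Delta$ requires circuits of size $\Omega(\Delta^{4/3}/\log^{1/3}\Delta)$.
Thus a depth lower bound of $n^{3/4+\delta}$ already implies a circuit size lower bound of $n^{1+\Omega(\delta)}$.

\paragraph{Programs.}
The proof does not use the fact that a gate has only two inputs.
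We derive Theorem~\ref{thm:circuit} from a statement about \emph{programs}.
A program of length $s$ computes $s$ bits one after another, and each bit is given by a formula, called an \emph{instruction}, in the input and \emph{all} earlier bits (see Definition~\ref{def:program}).

\begin{restatable}{theorem}{mainProgram}\label{thm:program}
Fix a constant $C$.
If $f$ is computed by a program of length $s\ge2$ whose instructions have depth at most $C\log s$, then
\[\FD(f)=O\bigl(s^{3/4}\log^{1/4}s\bigr).\]
\end{restatable}

The dependency graph of such a program may be complete, in which case no pebbling argument applies.

\subsection{Time Versus Alternating Time}

\paragraph{Deterministic machines.}
One instruction can look up the last value written to a given address, so programs capture random access to memory.
By a \emph{word RAM} running in time $t$ we mean one with words of $O(\log t)$ bits and a fixed set of word operations, each computable in time polynomial in the word length.
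As usual for sublinear time bounds, alternating machines have random access to their input.
We write $\Ot(T)$ for $O(T\polylog T)$.

\begin{restatable}{theorem}{mainMachine}\label{thm:machine}
Let $t=t(n)\ge n$ be computable from the binary representation of $n$ in time $\polylog t$.
Every language decided in time $t$ by a multitape Turing machine or a word RAM belongs to $\ATIME\bigl[\Ot(t^{3/4})\bigr]$.
\end{restatable}

This replaces the bound $O(t/\log t)$ of~\cite{DT85} and answers the question of~\cite{Wil25}.

\paragraph{Quantified Boolean formulas.}
Let QBF be the problem of deciding whether a fully quantified Boolean formula is true.
Williams~\cite{Wil08} proved a superlinear time lower bound for a succinctly encoded variant of QBF, and Lipton and Williams~\cite{LW13} proved lower bounds for QBF against uniform circuits of small depth.
A superlinear time lower bound for QBF itself remained open.
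Williams~\cite{Wil25} pointed out that it would follow from a polynomial speedup by alternation, and Theorem~\ref{thm:machine} gives the following exponent.

\begin{restatable}{corollary}{mainQBF}\label{cor:qbf}
For every $c<4/3$, no multitape Turing machine or word RAM decides QBF in time $O(n^c)$.
\end{restatable}

There is no restriction on the space used by the machine, beyond the word length.

\section{Proof Ideas}\label{sec:ideas}

This section gives an informal outline of the proof of Theorem~\ref{thm:program}.
All arithmetic is in characteristic two.

\subsection{Summing over Hash Values}

Let $u\in\bits^s$ be the sequence of bits computed by the program, which we call its transcript.
The output is the sum of $\beta_s\cdot\mathbf1[\beta=u]$ over all $\beta\in\bits^s$.
Each term has a shallow formula, because the instructions can be checked in parallel, but adding up $2^s$ terms costs depth $s$.

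Cut the transcript into blocks, and suppose that we had a hash function and a shallow decoder $P$ with the following two properties.
\begin{enumerate}
\item The hash value is short, and its coordinates depend on disjoint short pieces of $\beta$.
\item If $\beta$ agrees with $u$ before block $j$, then block $j$ of $P(\hash(\beta))$ is block $j$ of $u$.
\end{enumerate}
Looking at the first incorrect block shows that $\beta=u$ if and only if $\beta=P(\hash(\beta))$.
We could then group the terms of the sum by their hash value $z$.
For fixed $z$, the string $P(z)$ does not depend on $\beta$, so the sum over $\beta$ factors into a product of short sums, one for each piece.
The total depth would be about the length of the hash, plus the length of a piece, plus the depth of the decoder.

\subsection{Decoding in the Limit}

We achieve the second property only in a limit.
Take $R^2$ blocks and distribute them cyclically among $R$ registers.
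The first register holds the expansion
\[\beta^{(1)}+\mu_{R+1}\beta^{(R+1)}+\mu_{2R+1}\beta^{(2R+1)}+\dotsb,\qquad \mu_j=\eps_1\dotsm\eps_{j-1},\]
where $\beta^{(j)}$ is block $j$ and the $\eps_i$ are infinitesimals.
The other registers are similar.
If we know the earlier blocks in a register, we can subtract them, rescale, and read the next block with an infinitesimal error.
The decoder does not know these earlier blocks, but it can recompute them by running the program.

The decoder therefore keeps two estimates of every block.
The estimate $Q^{(j)}$ is read from a register, and the estimate $P^{(j)}$ is obtained by applying the instructions of block $j$ to $Q^{(1)},\dots,Q^{(j-1)}$.
To read $Q^{(j)}$ we only need $P^{(j-R)},P^{(j-2R)},\dots$.
Hence the decoder handles $R$ blocks at a time and finishes in $R$ rounds.

Rescaling magnifies the error of $P^{(i)}$ by negative powers of $\eps_i,\eps_{i+1},\dots$.
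This is harmless if we send $\eps_1,\eps_2,\dots$ to zero in this order, since the error of $P^{(i)}$ vanishes before the turn of $\eps_i$ comes (Lemma~\ref{lem:decoder}).

\subsection{Making the Limit Exact}

The limit we need is the constant term of a Laurent polynomial in the $\eps_i$.
If a finite field is larger than the degree, this constant term is the sum of the values of the polynomial at all points with nonzero coordinates.
After such a substitution, each coordinate of a register is a single field element, however many blocks went into it.
This is the source of the compression.

We write a block as $R$ digits of $h$ bits, and store each digit as an element of $\F_{2^h}$.
Extracting the bits of a digit takes a polynomial of degree about $2^h$.
If this degree were multiplied in at every round, the field would be too large to save anything.
But the extracting polynomial is additive, so the subtraction of earlier blocks can be made \emph{linear} in their estimated bits.
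As a result, the total degree is only $2^h\cdot s^{O(R)}$ (Lemma~\ref{lem:degree}).
For $h=\Theta(R\log s)$, a field element of $O(h)$ bits then stands for $Rh$ bits of the transcript.

The transcript has about $R^3h$ bits.
The sum over the $\eps_i$, the sum over hash values, and the decoder each cost depth $O(R^2h)$.
Since $h$ is about $R$, this gives the exponent $3/4$.

\paragraph{Earlier techniques.}
Cutting a computation into blocks and evaluating polynomial extensions of the blocks over a larger field is the approach of~\cite{CM24,Wil25}.
Recovering an exact value from perturbed ones by interpolation is standard for border rank~\cite{Bin80}, and sums over roots of unity play this role in~\cite{CM24}.
Subtracting earlier estimates before reading the next symbol is the classical idea of decision-feedback decoding.
The use of additive polynomials to obtain many linear equations from one field element is familiar from rank-metric codes~\cite{Gab85}.

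\section{Preliminaries}\label{sec:prelim}

Logarithms are to base two, and $[m]=\{1,\dots,m\}$.

\subsection{Formulas and Programs}

A \emph{formula over a field} is a binary tree whose inner nodes are sums and products and whose leaves are variables and constants.
A formula of depth $d$ computes a polynomial of degree at most $2^d$.
We arrange a sum or product of $m$ terms as a complete binary tree of depth $\lceil\log m\rceil$, padded with zeros or ones.

A formula of depth $d$ over $\F_2$ computes a Boolean function $f$ with $\FD(f)\le2d$.
To see this, replace $g+g'$ by $(g\wedge\neg g')\vee(\neg g\wedge g')$, replace products by conjunctions, and push negations to the leaves.

\begin{definition}\label{def:program}
A \emph{program} of length $s$ consists of formulas $\varphi_1,\dots,\varphi_s$ over $\F_2$, called \emph{instructions}, where $\varphi_p$ has variables $x_1,\dots,x_n$ and $y_1,\dots,y_{p-1}$.
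Its \emph{transcript} on $x\in\bits^n$ is the string $u\in\bits^s$ given by
\[u_p=\varphi_p(x;u_1,\dots,u_{p-1}),\]
and its output is $u_s$.
\end{definition}

\subsection{Finite Fields}\label{sec:fields}

For every $m\ge0$, the polynomial $X^{2\cdot3^m}+X^{3^m}+1$ is irreducible over $\F_2$~\cite[Theorem~1.1.28]{vL99}.
Let $h=2\cdot3^m$, and put
\[K=\F_2[\zeta]/(\zeta^{3h}+\zeta^{3h/2}+1).\]
This field has $2^{3h}$ elements, which we represent in the basis $1,\zeta,\dots,\zeta^{3h-1}$.
The element $\zeta^3$ generates a subfield $H$ with $2^h$ elements and basis $\omega_b=\zeta^{3(b-1)}$, $b\in[h]$.

The polynomial $T(Y)=\sum_{e=0}^{h-1}Y^{2^e}$ restricts to the trace from $H$ to $\F_2$.
Let $\theta_1,\dots,\theta_h\in H$ be the dual basis, so that $T(\theta_b\omega_{b'})=\mathbf1[b=b']$.
For $\gamma\in\bits^h$, and for elements $y,\mu$ of any commutative ring containing $K$, define
\[\langle\gamma\rangle=\sum_{b=1}^h\gamma_b\omega_b,\qquad
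U(y)=\bigl(T(\theta_by)\bigr)_{b\in[h]},\qquad
M(\mu)=\bigl(T(\theta_b\omega_{b'}\mu)\bigr)_{b,b'\in[h]}.\]
Thus $\langle\cdot\rangle$ packs $h$ bits into one field element, $U$ unpacks them, and $M(\mu)$ is an $h\times h$ matrix.

\begin{lemma}\label{lem:unpack}
The map $U$ is additive, and $U(\mu\langle\gamma\rangle)=M(\mu)\gamma$ for every $\gamma\in\bits^h$.
The matrix $M(1)$ is the identity, and every entry of $M(\mu)$ is a $K$-linear combination of $\mu,\mu^2,\mu^4,\dots,\mu^{2^{h-1}}$.
\end{lemma}
\begin{proof}
Squaring is additive in characteristic two, so $T$ and $U$ are additive.
Hence $U(\mu\langle\gamma\rangle)$ is the sum of the vectors $U(\mu\omega_{b'})$ with $\gamma_{b'}=1$, and these vectors are the corresponding columns of $M(\mu)$.
The other two claims follow from the definitions of $\theta_b$ and $T$.
\end{proof}

The next lemma converts formulas over $K$ into formulas over $\F_2$.

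\begin{lemma}\label{lem:field}
Suppose that a formula over $K$ has depth $\Delta$ and at most $\Delta_\times$ product gates on every path.
Then, for Boolean inputs, each of the $3h$ coordinates of its value is computed by a formula over $\F_2$ of depth $\Delta+O(\Delta_\times\log h)$.
\end{lemma}
\begin{proof}
A coordinate of a leaf is a variable or a constant, and addition is coordinatewise.
Coordinate $k$ of a product $gg'$ equals $\sum_{i,j}m_{ijk}\,g_ig'_j$, where $m_{ijk}\in\F_2$ is coordinate $k$ of $\zeta^{i+j}$.
This expression has depth $O(\log h)$.
\end{proof}

\subsection{Laurent Polynomials}\label{sec:laurent}

Let $\cL=K[\eps_1^{\pm1},\dots,\eps_L^{\pm1}]$.
For $G\in\cL$, let $\|G\|$ be the largest absolute value of an exponent of any variable in $G$, with $\|0\|=0$.
Then $\|G+G'\|\le\max\{\|G\|,\|G'\|\}$ and $\|GG'\|\le\|G\|+\|G'\|$.
For a vector or a matrix, $\|\cdot\|$ denotes the maximum over the entries.

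\begin{lemma}\label{lem:constant}
If $\|G\|<|K|-1$, then the constant term of $G$ equals $\sum_{a\in(K^*)^L}G(a)$.
\end{lemma}
\begin{proof}
The sum $\sum_{a\in K^*}a^e$ is zero for $0<|e|<|K|-1$.
For $e=0$ it is $|K|-1$, which equals one in $K$.
Apply this to every variable of every monomial.
\end{proof}

We express successive limits by means of the lexicographic order.
For $0\le k\le L$, let $A_k$ be the $K$-span of the monomials $\eps_1^{e_1}\dotsm\eps_L^{e_L}$ for which $(e_1,\dots,e_k)$ is either zero or has a positive first nonzero entry.
Let $I_k$ be the span of those for which $(e_1,\dots,e_k)$ is nonzero and has a positive first nonzero entry.
Informally, $A_k$ consists of the elements that have a limit as $\eps_1,\dots,\eps_k$ tend to zero in turn, and $I_k$ of those whose limit is zero.

The following facts are immediate from the definition.
The set $A_k$ is a ring containing $K$, the set $I_k$ is an ideal of $A_k$, and every element of $I_k$ has constant term zero.
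Moreover,
\begin{equation}\label{eq:chain}
0=I_0\subseteq I_1\subseteq\dots\subseteq I_L\subseteq A_L\subseteq\dots\subseteq A_1\subseteq A_0=\cL.
\end{equation}
Congruences between vectors are understood coordinatewise.

\section{From Programs to Shallow Formulas}\label{sec:formula}

The goal of this section is Theorem~\ref{thm:program}.

\mainProgram*

We first record its consequence for circuits.

\mainCircuit*
\begin{proof}
List the gates in topological order, ending with the output gate.
Every function of two bits $g,g'$ has the form $c_0+c_1g+c_2g'+c_3gg'$ over $\F_2$.
So the circuit is a program of length at most $s$ with instructions of depth at most four, and Theorem~\ref{thm:program} applies.
\end{proof}

\subsection{Blocks}

Fix a program of length $s$ with instructions of depth at most $d\le C\log s$.
We may assume that $s$ is large in terms of $C$.
Put
\[\lambda=d+2\lceil\log s\rceil,\qquad R=\lceil(s/\lambda)^{1/4}\rceil,\]
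and let $h$ be the least number of the form $2\cdot3^m$ with $h\ge2R\lambda$.
Thus $h<6R\lambda$.
We use $L$ blocks of $B$ bits each, and $N$ bits in total, where
\[L=R^2,\qquad B=Rh,\qquad N=LB=R^3h.\]
These choices give
\begin{equation}\label{eq:size}
s\le N=O(s),\qquad R^2h=O\bigl(s^{3/4}\log^{1/4}s\bigr).
\end{equation}
Put $D=B\cdot2^d$.
Since $s$ is large, we have $2N\le s^2$, and therefore
\begin{equation}\label{eq:lambda}
2D\le2^\lambda,\qquad N+1\le2^\lambda.
\end{equation}

Extend the program to length $N$ by instructions that copy the preceding bit, so that its output is $u_N$.
For a vector $v$ of length $N$, we write $v^{(1)},\dots,v^{(L)}$ for its consecutive blocks of length $B$.
Subscripts $p\in[N]$ refer to individual positions.

For each $j\in[L]$, define a vector of $B$ polynomials over $\F_2$ by
\begin{equation}\label{eq:block}
\Phi_j\bigl(x;y^{(1)},\dots,y^{(j-1)}\bigr)=
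\sum_{\gamma\in\bits^B}\gamma\prod_{p\text{ in block }j}
\Bigl(1+\gamma_p+\varphi_p\bigl(x;y^{(1)},\dots,y^{(j-1)},\gamma\bigr)\Bigr).
\end{equation}
Here the coordinates of $\gamma$ are indexed by the positions of block $j$, and $\varphi_p$ reads only the positions before $p$.

\begin{lemma}\label{lem:block}
Every coordinate of $\Phi_j$ has degree at most $D$.
If $u$ is the transcript on $x$, then $\Phi_j(x;u^{(1)},\dots,u^{(j-1)})=u^{(j)}$.
\end{lemma}
\begin{proof}
Each product in~\eqref{eq:block} has $B$ factors of degree at most $2^d$.
Now substitute the earlier blocks of $u$ for the variables $y$.
The product is one if every bit of $\gamma$ is the value of its instruction on the preceding bits, and it is zero otherwise.
By induction on the position, the first case occurs exactly when $\gamma=u^{(j)}$.
\end{proof}

\subsection{The Hash and the Decoder}

Take $K$ and $\cL$ as in Section~\ref{sec:prelim}, with the above values of $h$ and $L$.
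Cut every block into $R$ \emph{digits} of $h$ bits, and let $\langle\cdot\rangle$, $U$, and $M(\mu)$ act on each digit separately.
Thus $\langle\cdot\rangle$ maps $\bits^B$ to $H^R$, the map $U$ sends vectors of length $R$ to vectors of length $B$, and $M(\mu)$ is now a block-diagonal $B\times B$ matrix.
Lemma~\ref{lem:unpack} remains valid for these maps.
Put
\[\mu_j=\eps_1\dotsm\eps_{j-1},\qquad M_{ij}=M(\mu_i/\mu_j).\]
In what follows, $i\sim j$ means that $i$ and $j$ are equal modulo $R$, and all block indices lie in $[L]$.

The hash of $\beta\in\bits^N$ is an $R\times R$ array over $\cL$.
Its rows are the \emph{registers}
\begin{equation}\label{eq:hash}
\hash(\beta)_c=\sum_{i\sim c}\mu_i\bigl\langle\beta^{(i)}\bigr\rangle\in\cL^R,\qquad c\in\mathbb Z/R\mathbb Z.
\end{equation}
The entry in row $c$ and column $r$ depends only on the $r$th digits of the $R$ blocks $i\sim c$.
For an entry $\kappa=(c,r)$, let $S_\kappa\subseteq[N]$ be the set of positions of these digits.
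The $R^2$ sets $S_\kappa$ partition $[N]$, and each has size $Rh$.

Let $z$ be an $R\times R$ array of variables, with rows $z_c$.
For $j=1,\dots,L$ in turn, define
\begin{align}
P^{(j)}&=\Phi_j\bigl(x;Q^{(1)},\dots,Q^{(j-1)}\bigr),\label{eq:P}\\
Q^{(j)}&=U\bigl(z_{j\bmod R}/\mu_j\bigr)+\sum_{i<j,\ i\sim j}M_{ij}P^{(i)}.\label{eq:Q}
\end{align}
The coordinates of $P=(P^{(1)},\dots,P^{(L)})$ and of $Q$ are polynomials in $x$ and $z$ with coefficients in $\cL$.
We call $P$ the \emph{decoder}.

Until the end of Section~\ref{sec:term}, fix an input $x\in\bits^n$ with transcript $u$.
Write $P[\beta],Q[\beta]\in\cL^N$ for the values of $P$ and $Q$ at this $x$ and at $z=\hash(\beta)$.
Lemma~\ref{lem:unpack} gives
\[U\bigl(\hash(\beta)_{j\bmod R}/\mu_j\bigr)=\sum_{i\sim j}M_{ij}\beta^{(i)},\]
and $M_{jj}$ is the identity.
Substituting this into~\eqref{eq:Q}, we obtain
\begin{equation}\label{eq:error}
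Q^{(j)}[\beta]=\beta^{(j)}
+\sum_{i>j,\ i\sim j}M_{ij}\beta^{(i)}
+\sum_{i<j,\ i\sim j}M_{ij}\bigl(\beta^{(i)}+P^{(i)}[\beta]\bigr).
\end{equation}
The first sum is the error caused by later blocks.
The second is the error left after subtracting the estimates of earlier blocks.

The next lemma is the core of the proof.
It says that, in the limit, the decoder is correct for one block beyond any correct prefix of $\beta$.

\begin{lemma}\label{lem:decoder}
Let $0\le k\le L$, and suppose that $\beta^{(i)}=u^{(i)}$ for all $i\le k$.
Then, for every $j\in[L]$,
\begin{enumerate}
\item[(a)] all coordinates of $P^{(j)}[\beta]$ and $Q^{(j)}[\beta]$ lie in $A_k$;
\item[(b)] if $j\le k+1$, then $P^{(j)}[\beta]\equiv u^{(j)}\pmod{I_k}$;
\item[(c)] if $j\le k$, then $Q^{(j)}[\beta]\equiv u^{(j)}\pmod{I_k}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $k$ and, for each $k$, induction on $j$.

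Consider $P^{(j)}[\beta]$ first.
By the inner induction, the vectors $Q^{(1)}[\beta],\dots,Q^{(j-1)}[\beta]$ have coordinates in $A_k$.
Since $A_k$ is a ring, \eqref{eq:P} shows that the same is true of $P^{(j)}[\beta]$.
If $j\le k+1$, these vectors are congruent to $u^{(1)},\dots,u^{(j-1)}$ modulo $I_k$, by~(c) for smaller $j$.
Lemma~\ref{lem:block} then gives~(b).

Now consider $Q^{(j)}[\beta]$.
We examine the terms of the two sums in~\eqref{eq:error}.
Recall that the entries of $M_{ij}$ are $K$-linear combinations of positive powers of $\mu_i/\mu_j$.

\emph{Terms with $i>j$.}
Here $\mu_i/\mu_j=\eps_j\dotsm\eps_{i-1}$.
This monomial lies in $A_k$, and it lies in $I_k$ if $j\le k$.
The same therefore holds for the coordinates of $M_{ij}\beta^{(i)}$.

\emph{Terms with $i<j$ and $i\le k$.}
Here $\mu_i/\mu_j=(\eps_i\dotsm\eps_{j-1})^{-1}$ does not involve $\eps_1,\dots,\eps_{i-1}$, so the entries of $M_{ij}$ lie in $A_{i-1}$.
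Since $i-1<k$, the outer induction allows us to apply~(b) with $i-1$ in place of $k$.
This gives
\[P^{(i)}[\beta]\equiv u^{(i)}=\beta^{(i)}\pmod{I_{i-1}}.\]
As the characteristic is two, the coordinates of $\beta^{(i)}+P^{(i)}[\beta]$ lie in $I_{i-1}$.
Since $I_{i-1}$ is an ideal of $A_{i-1}$, the coordinates of the whole term lie in $I_{i-1}\subseteq I_k$.

\emph{Terms with $k<i<j$.}
Again the entries of $M_{ij}$ lie in $A_{i-1}$, and now $A_{i-1}\subseteq A_k$ by~\eqref{eq:chain}.
The coordinates of $P^{(i)}[\beta]$ lie in $A_k$ by the inner induction, so those of the term do too.

All three kinds of terms lie in $A_k$, which completes~(a).
If $j\le k$, there are no terms of the third kind, and the others lie in $I_k$.
Hence $Q^{(j)}[\beta]\equiv\beta^{(j)}=u^{(j)}\pmod{I_k}$, which is~(c).
\end{proof}

\subsection{The Output as a Constant Term}\label{sec:term}

We compare every string with the decoding of its own hash.
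Define
\begin{equation}\label{eq:F}
F=\sum_{\beta\in\bits^N}P_N[\beta]\prod_{p=1}^N\bigl(1+\beta_p+P_p[\beta]\bigr)\in\cL.
\end{equation}

\begin{lemma}\label{lem:output}
The constant term of $F$ is $u_N$.
\end{lemma}
\begin{proof}
Suppose that $\beta\ne u$.
Let $j$ be the first block in which they differ, and let $p$ be a position in this block with $\beta_p\ne u_p$.
Apply Lemma~\ref{lem:decoder} with $k=j-1$.
All factors of the term of $\beta$ in~\eqref{eq:F} lie in $A_k$, and
\[1+\beta_p+P_p[\beta]\equiv1+\beta_p+u_p=0\pmod{I_k}.\]
So this term lies in $I_k$, and its constant term is zero.

For $\beta=u$, apply the lemma with $k=L$.
Modulo $I_L$, every factor of the product is one, and $P_N[u]$ is $u_N$.
Hence the constant term of this term is $u_N$.
\end{proof}

To extract the constant term by Lemma~\ref{lem:constant}, we need to bound the exponents of $F$.

\begin{lemma}\label{lem:degree}
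We have $\|F\|\le2^{2h}<|K|-1$.
\end{lemma}
\begin{proof}
For $0\le\rho\le R$, let $E_\rho$ be the maximum of $\|P^{(j)}[\beta]\|$ over all $\beta$ and all $j\le\rho R$, with $E_0=0$.
Every exponent in $\mu_i/\mu_j$ is $-1$, $0$, or $1$, so $\|M_{ij}\|\le2^{h-1}$.
If $j\le\rho R$, then every index $i<j$ with $i\sim j$ satisfies $i\le(\rho-1)R$.
Hence~\eqref{eq:error} gives $\|Q^{(j)}[\beta]\|\le2^{h-1}+E_{\rho-1}$ for all such $j$.
By~\eqref{eq:P} and Lemma~\ref{lem:block},
\[E_\rho\le D\,(2^{h-1}+E_{\rho-1}),\]
and induction gives $E_\rho\le(2D)^\rho\,2^{h-1}$.

Every term of~\eqref{eq:F} has $N+1$ factors.
Using~\eqref{eq:lambda} and $h\ge2R\lambda$, we conclude that
\[\|F\|\le(N+1)(2D)^R\,2^{h-1}\le2^{(R+1)\lambda+h}\le2^{2h}<2^{3h}-1.\qedhere\]
\end{proof}

\subsection{The Formula}\label{sec:final}

For $a\in(K^*)^L$ and $z\in K^{R\times R}$, let $P_p(a,z)$ and $Q_p(a,z)$ be the values of $P_p$ and $Q_p$ at $\eps=a$ and at this $z$.
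They are polynomials in $x$ over $K$.
Similarly, let $\hash(a,\beta)\in K^{R\times R}$ be the value of $\hash(\beta)$ at $\eps=a$.
Its entry $\kappa$ depends only on the restriction $\gamma$ of $\beta$ to $S_\kappa$, and we denote this entry by $\hash_\kappa(a,\gamma)$.
Define
\begin{equation}\label{eq:W}
W_\kappa(a,z)=\sum_{\gamma\in\bits^{S_\kappa}}\mathbf1\bigl[\hash_\kappa(a,\gamma)=z_\kappa\bigr]\prod_{p\in S_\kappa}\bigl(1+\gamma_p+P_p(a,z)\bigr).
\end{equation}

\begin{lemma}\label{lem:identity}
For every $x\in\bits^n$, the output of the program is
\begin{equation}\label{eq:main}
u_N=\sum_{a\in(K^*)^L}\ \sum_{z\in K^{R\times R}}P_N(a,z)\prod_\kappa W_\kappa(a,z).
\end{equation}
\end{lemma}
\begin{proof}
Lemmas~\ref{lem:constant}, \ref{lem:output}, and~\ref{lem:degree} give $u_N=\sum_aF(a)$.
Evaluation at $a$ is a homomorphism of $K$-algebras, so it sends $P_p[\beta]$ to $P_p(a,\hash(a,\beta))$.
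Grouping the strings $\beta$ by their hash values, we get
\[F(a)=\sum_{z\in K^{R\times R}}P_N(a,z)\sum_{\beta\in\bits^N}\mathbf1[\hash(a,\beta)=z]\prod_{p=1}^N\bigl(1+\beta_p+P_p(a,z)\bigr).\]
Both the indicator and the product over $p$ split into factors indexed by $\kappa$, where factor $\kappa$ depends only on the restriction of $\beta$ to $S_\kappa$.
Since the sets $S_\kappa$ partition $[N]$, the inner sum equals $\prod_\kappa W_\kappa(a,z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:program}]
We read~\eqref{eq:main} as a formula over $K$ in the variables $x$, expanding its terms by~\eqref{eq:W}, \eqref{eq:P}, \eqref{eq:block}, and~\eqref{eq:Q}.
Each term of the two outer sums has fixed $a$ and $z$.
Within such a term, the indicators in~\eqref{eq:W}, the vectors $U(z_c/\mu_j)$, and the matrices $M_{ij}$ are constants.

We first bound the depth of the decoder.
Let $\Delta_\rho$ be the largest depth of a coordinate of $P^{(j)}(a,z)$ with $j\le\rho R$, and put $\Delta_0=0$.
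For such $j$, a coordinate of $Q^{(j)}(a,z)$ is an affine combination of at most $N$ coordinates of $P$ from the first $(\rho-1)R$ blocks.
It therefore has depth $\Delta_{\rho-1}+O(\log s)$.
Applying~\eqref{eq:block} adds $B$ levels of sums and $d+O(\log s)$ further levels.
Thus
\[\Delta_\rho\le\Delta_{\rho-1}+B+O(\lambda),\]
and only $O(\lambda)$ of the new levels on any path are products.
Hence every $P_p(a,z)$ has depth $RB+O(R\lambda)$, with $O(R\lambda)$ products on every path.

Above the decoder, the sum over $a$ has depth at most $3hL$, the sum over $z$ has depth $3hR^2$, and the sum in~\eqref{eq:W} has depth $Rh$.
The remaining gates in~\eqref{eq:W} and~\eqref{eq:main} add depth $O(\log s)$.
Since $L=R^2$, $B=Rh$, and $R\lambda\le h$, the whole formula has depth $O(R^2h)$, with $O(R\lambda)$ products on every path.

Its value is $u_N\in\F_2$, which is the coefficient of $1$ in our basis of $K$.
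By Lemma~\ref{lem:field}, this coefficient has a formula over $\F_2$ of depth
\[O(R^2h)+O(R\lambda\log h)=O(R^2h),\]
where we used $R\lambda\le h$ and $\log h=O(R^2)$.
Converting to a De Morgan formula at most doubles the depth, and~\eqref{eq:size} finishes the proof.
\end{proof}

\section{Alternating Time}\label{sec:uniform}

Section~\ref{sec:explicit} shows that the formula constructed above can be evaluated by an alternating machine.
Section~\ref{sec:ram} applies this to deterministic machines, and Section~\ref{sec:qbf} derives the lower bound for QBF.

\subsection{Explicit Programs}\label{sec:explicit}

We name a node of a formula by the path that leads to it from the root.
Its \emph{label} is its gate type, its constant, or the name of its variable.
Consider a family of programs, one for each input length $n$, of length $s=s(n)\ge n$ and with instructions of depth at most $d(n)=O(\log s)$.
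We call the family \emph{explicit} if the following can be computed in time $\polylog s$ from arguments given in binary: the numbers $s(n)$ and $d(n)$, and the label of any given node of any given instruction.

\begin{lemma}\label{lem:explicit}
The language computed by an explicit family of programs belongs to $\ATIME[\Ot(s^{3/4})]$.
\end{lemma}
\begin{proof}
Put $\tau=R^2h=\Ot(s^{3/4})$, and let $\Psi$ be the formula over $\F_2$ of depth $O(\tau)$ constructed in Section~\ref{sec:final}.
To give $\Psi$ a regular shape, let $a$ range over all of $K^L$, multiply each term by the constant $\mathbf1[a\in(K^*)^L]$, and interpret $1/0$ as zero.
This changes neither the value nor the depth bound.

We first show that a deterministic multitape machine, given $n$ and a path in $\Psi$, can compute the label of the corresponding node in time $\Ot(\tau)$.
The machine follows the path through the definitions.
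Sums and products are complete binary trees, so the bits of the path spell out the index of the chosen term or factor.
The machine stores $a$, $z$, the most recent summation string $\gamma$ from~\eqref{eq:W} or~\eqref{eq:block}, and a constant number of indices of $O(\log s)$ bits.
These indices specify the current position, the current node of an instruction, and the current coordinate in $K$.
Each bit of the path is processed in time $\polylog s$, using explicitness inside the instructions.
The shape of $\Psi$ does not depend on the values of its constants, so no arithmetic in $K$ is needed on the way.

If the path ends at a gate or a variable, its label is now known.
Otherwise the machine must compute a single constant.
Apart from zeros, ones, and bits of $\gamma$, the possible constants are:
\begin{itemize}
\item the indicator of $a\in(K^*)^L$, or an indicator in~\eqref{eq:W};
\item a coefficient $m_{ijk}$ from Lemma~\ref{lem:field};
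\item a coordinate of an entry of $U(z_c/\mu_j)$ or of $M_{ij}$, evaluated at $a$.
\end{itemize}
Multiplication in $K$ takes time $\Ot(h)$: use fast integer multiplication~\cite{SS71} to multiply the two polynomials, and reduce modulo the trinomial.
All values $\mu_j(a)$ are obtained with $L$ multiplications, in time $\Ot(\tau)$.
An inverse or a value of $T$ takes $O(h)$ multiplications.
To find the dual basis, we invert the matrix $(T(\omega_b\omega_{b'}))_{b,b'}$ over $\F_2$.
Its entries depend only on $b+b'$, so it can be computed and inverted in time $\Ot(h^3)$.
This is $\Ot(\tau)$ because $h=O(R\log s)$.
Given these values, each constant in the list takes $O(h)$ further field operations.
This proves the claim about labels.

The alternating machine now evaluates $\Psi$ in the standard way~\cite{Ruz81}.
It finds $n$ by binary search, and then maintains a path and a claimed value for the node at its end.
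Initially the node is the root and the claimed value is one.
At each step it guesses whether the node is a sum, a product, or a leaf.
If it guesses a leaf, it computes the label and checks both the guess and the claim, reading at most one input bit.
If it guesses a gate, it also guesses values for the two children that are consistent with the claim.
It then branches universally, either checking the gate type by computing the label, or moving to one of the children with its guessed value.
A clock makes the machine reject when the path or the label computation exceeds its bound.

By induction on the height of a node, the machine accepts from that node exactly when the claimed value is correct.
Every branch takes $O(\tau)$ steps down the formula and computes at most one label, so the running time is $\Ot(\tau)$.
\end{proof}

\subsection{Random-Access Machines}\label{sec:ram}

\mainMachine*
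\begin{proof}
We put both kinds of machine into a common form.
The memory is an array of bits with addresses of length $w=O(\log t)$.
It initially contains $x_i$ at address $i$ for $i\in[n]$, and zeros elsewhere.
The machine has a state of $w$ bits, whose initial value depends only on $n$.
In each step, the state determines an address and the machine reads the bit stored there.
The state and this bit then determine the bit written back and the next state.
All these functions are computable in time $\polylog t$.

A Turing machine takes this form if we keep its head positions in the state and assign separate ranges of addresses to its tapes.
For a word RAM, we keep the registers in the state and transfer words one bit at a time.
In both cases $t'=O(t\log t)$ steps suffice, and we may assume that the answer is a fixed bit of the state after step $t'$.

We now describe an explicit program.
It first lists the bits of the initial state.
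For each step $k\le t'$, it then lists the address $\alpha_k$, the bit $r_k$ that is read, the bit $v_k$ that is written, and the new state.
Its last instruction copies the answer.
The length is $s=O(t'w)=\Ot(t)$.

Every bit other than the $r_k$ is a function $g$ of at most $w+1$ earlier bits $y_i$, and $g$ is computable in time $\polylog t$.
Its instruction is
\[\sum_\gamma g(\gamma)\prod_i(1+\gamma_i+y_i),\]
which has depth $O(\log t)$.

The bit $r_k$ is the last bit written to address $\alpha_k$, or the initial content of that address if it has not been visited.
Let $e_{\ell k}=\mathbf1[\alpha_\ell=\alpha_k]$, which is a product of $w$ affine forms.
Then
\[r_k=\sum_{\ell<k}e_{\ell k}\,v_\ell\prod_{\ell<\ell'<k}(1+e_{\ell'k})
+\Bigl(\sum_{i=1}^n\mathbf1[\alpha_k=i]\,x_i\Bigr)\prod_{\ell<k}(1+e_{\ell k}),\]
which is again a formula of depth $O(\log t)$.

In all these instructions, the label of a node is determined by arithmetic on indices and at most one evaluation of a function $g$.
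Hence the family is explicit, and Lemma~\ref{lem:explicit} gives alternating time $\Ot(s^{3/4})=\Ot(t^{3/4})$.
\end{proof}

\subsection{Quantified Boolean Formulas}\label{sec:qbf}

The implication from a speedup to a lower bound for QBF is known~\cite{Wil08,LW13,Wil25}, and we include it to obtain the exponent.
It rests on two standard facts about alternating multitape machines.

First, every language in $\ATIME[n^2]$ reduces to QBF in deterministic multitape time $\Ot(n^2)$.
Indeed, acceptance can be written as $O(n^2)$ alternately quantified bits followed by a deterministic computation of $O(n^2)$ steps.
The quasilinear Cook--Levin theorem~\cite{Sch78,Coo88} expresses this computation by an existentially quantified formula, constructible in time $\Ot(n^2)$.

Second, the time hierarchy theorem for alternating machines~\cite{PPR80} gives
\[\ATIME[n^2]\not\subseteq\ATIME[n^{2-\delta}]\qquad\text{for every }0<\delta<1.\]

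\mainQBF*
\begin{proof}
Suppose that QBF can be decided in time $O(n^c)$, and choose a rational number $c'$ with $\max\{1,c\}<c'<4/3$.
By the first fact, every language in $\ATIME[n^2]$ is decided by a word RAM in time $O(n^{2c'})$.
Theorem~\ref{thm:machine} then places it in $\ATIME[\Ot(n^{3c'/2})]$.
This time bound exceeds $n$, and each branch of the simulation reads at most one input bit after finding $n$, so sequential access to the input suffices.
Since $3c'/2<2$, this contradicts the second fact.
\end{proof}

\section{Open Problems}\label{sec:open}

We do not know whether the exponent $3/4$ is optimal, and our simulation uses many gates and many alternations.

\paragraph{The exponent.}
Alternating time is contained in space~\cite{CKS81}.
A uniform positive answer to the following question would therefore strengthen the theorem of Williams~\cite{Wil25}, up to logarithmic factors.

\begin{question}
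Does every function with a circuit of size $s$ have formula depth $\Ot(\sqrt s)$?
\end{question}

One cost in our proof is the separate variable $\eps_j$ for every block.
Each such variable adds $3h$ to the depth, which forces us to use blocks of $R$ digits.
If the constant term could be extracted at no cost, blocks of a single digit would give the exponent $2/3$.

\paragraph{Few alternations.}
The machine in Theorem~\ref{thm:machine} alternates at every level of its formula.
The bounded version of the problem, also mentioned in~\cite{Wil25}, remains open.

\begin{question}
Are there constants $k$ and $\delta>0$ such that $\TIME[t]\subseteq\Sigma_k\TIME[t^{1-\delta}]$?
\end{question}

\paragraph{Small circuits of small depth.}
The sums in~\eqref{eq:main} have $2^{\Theta(R^2h)}$ terms, so our construction has exponential size even when gates are shared.

\begin{question}
Is there a constant $\delta>0$ such that every circuit of size $s$ is equivalent to a circuit of depth $O(s^{1-\delta})$ and size $2^{s^{o(1)}}$?
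\end{question}

\end{document}
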